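# Exponentially many concordances of discs from two trivalent graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Botvinnik and Watanabe showed that the classes in $\pi_*B\mathrm{Diff}_\partial(D^d)$ built from trivalent graphs lift to the concordance space. For every even $d\ge4$ we show that the rational classes which lift contain a free Lie algebra, detected by graphs arbitrarily far from trivalent. Their rank grows exponentially. In dimension four there are nonzero such classes in every degree $q\ge45$. In particular, $\pi_i\mathrm{Diff}(S^4)\otimes\mathbb Q\neq0$ for all $i\ge44$.

## 1. Introduction

Write $\pi_*^{\mathbb Q}=\pi_*\otimes\mathbb Q$. For a compact manifold $X$, let $C(X)=\mathrm{Diff}_\sqcup(X\times I)$ be the group of concordances, and put
$$R_q(X)=\operatorname{im}\big(\pi_q^{\mathbb Q}BC(X)\to\pi_q^{\mathbb Q}B\mathrm{Diff}_\partial(X)\big).$$
The *excess* of a graph is $2\,\#\text{edges}-3\,\#\text{vertices}$, so trivalent graphs have excess $0$.

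### Previous results

Let $\mathcal A_k$ be the space of connected trivalent graphs with $2k$ vertices modulo IHX.

* Watanabe [Wa1, Wa2] proved that Kontsevich's characteristic classes [Ko] map $\pi^{\mathbb Q}_{k(d-3)}B\mathrm{Diff}_\partial(D^d)$ onto $\mathcal A_k$ for $d\ge4$ and $k\ge2$. The main theorem of Botvinnik and Watanabe [BW1] shows that his classes lie in $R_{k(d-3)}(D^d)$. Lin and Xie [LX] detected these classes in $\mathrm{Top}(4)$.
* Botvinnik and Watanabe [BW2] recently realised graphs of excess at most $\mu$ as chains on the framed classifying space, for even $d\ge2\mu^2+8\mu+10$. They announce nontriviality results, including one for the five-spoked wheel class when $d\ge34$.
* In high dimensions, the groups $\pi^{\mathbb Q}_*B\mathrm{Diff}_\partial(D^d)$ are known in ranges of degrees [KuRW, KrRW]. For $d\ge6$, the Pontryagin–Weiss classes give an infinite family, with one class in every fourth large degree [KK3].

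For even $d$, the space $\mathcal A_k$ is, to my knowledge, known to be nonzero for only finitely many $k$. So these results give only finitely many nonzero groups $\pi_q^{\mathbb Q}B\mathrm{Diff}_\partial(D^4)$. They do not give exponential growth in any fixed even dimension.

### New results

Let $\mathfrak f$ be the free Lie algebra over $\mathbb Q$ on generators $a$ and $b$ of weights $3$ and $8$. Let $\ell_w$ be the dimension of its weight $w$ part, so that
$$\prod_w(1-z^w)^{\ell_w}=1-z^3-z^8 .$$
Witt's formula gives $\ell_w\sim\lambda^w/w$, where $\lambda=1.146\ldots$ is the positive root of $\lambda^8=\lambda^5+1$.

**Theorem 1.** *Let $d\ge4$ be even.*

(a) *$\dim R_q(D^d)\ge\ell_w$ for $q=(d-2)w-d$ and every $w\ge3$.*

(b) *$\dim R_q(D^d)\ge\ell_w$ for $q=(d-2)w-3d+1$ and every $w\ge8$.*

*The classes in* (a) *form a copy of $\mathfrak f$ under the Samelson product of $\mathrm{PL}(d)$. They map isomorphically onto the Lie subalgebra of graph homology generated by the Grothendieck–Teichmüller classes $\sigma_3$ and $[\sigma_3,\sigma_5]$. In weight $w$, the detecting graphs have excess $w-3$.*

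**Corollary 2.** *The group $R_q(D^4)$ is nonzero for*
$$q=2,\,5,\,11,\,12,\,17,\,18,\,23,\,24,\,27,\,29,\,30,\ 33\text{–}36,\ 39\text{–}43$$
*and for all $q\ge45$. Its dimension exceeds $1.07^q$ for all large $q$. The same holds for $\pi^{\mathbb Q}_{q-1}C(D^4)$ and $\pi^{\mathbb Q}_{q-1}\mathrm{Diff}(S^4)$.*

**Corollary 3.** *Let $d\ge4$ be even.*

(a) *The bounds of Theorem 1 hold for $R_q(X)$, for every nonempty compact smooth $d$-dimensional submanifold $X\subset\mathbb R^d$.*

(b) *They also hold for $\pi^{\mathbb Q}_{q+d}\mathrm{Top}(d)$.*

(c) *$\dim\pi_q^{\mathbb Q}BC(D^{d-1})\ge\ell_w$ for $q=(d-2)w-d$ and odd $w\ge3$.*

Thus the rational homotopy of $C(D^n)$ grows exponentially along an arithmetic progression of degrees, for every $n\ge3$. We do not claim that the new lifts have the two-handle form of the lifts in [BW1].

### Method

We start from two of the classes lifted in [BW1], those with 4 and 10 vertices. In §3 we show that they are detected by the action of $\mathrm{PL}(d)$ on the rational little discs operad. In §4 we use the tangent bundle of $S^d$ to construct a derivation $D$ on $\pi_*^{\mathbb Q}\mathrm{PL}(d)$ that preserves the kernel of stabilisation. In §§5–6 we show that $D$ carries the 10-vertex class to a class detected by $[\sigma_3,\sigma_5]$. Brown's theorem then gives freeness.

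Several ideas come from elsewhere. The relation between Watanabe's classes and operad automorphisms is proposed in Randal-Williams's survey [RW]. Section 3 adapts the face cancellations of Kontsevich and of Kuperberg–Thurston [KT]; see [Ch, LX] for related invariance results. The derivation $D$ is a topological counterpart of the second differential in the spectral sequence of Khoroshkin–Willwacher–Živković [KWZ], whose relation to rotations is explained in [KW]. A geometric realisation of the graph bracket has also been pursued by Chen, Koytcheff and Kupers; it is not used here.

## 2. Results that we use

From now on $d\ge4$ is even. Let $E_d$ be the little $d$-discs operad, $E_{d,\le r}$ its truncation to arity at most $r$, and $E_d^{\mathbb Q}$ its rationalisation. All automorphism spaces of operads are derived. The standard action of $\mathrm O(d)$ on $E_d$ factors through $\mathrm{Top}(d)$ [BdBW, KK2], giving maps
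$$B\mathrm O(d)\to B\mathrm{PL}(d)\to B\mathrm{Top}(d)\to B\mathrm{Aut}(E_d)\to B\mathrm{Aut}(E_d^{\mathbb Q}).\tag{1}$$

### Topology

**(T1) Morlet's theorem** [BL]. In every dimension $n$, including $4$, the derivative and the Alexander trick give a fibre sequence
$$\mathrm{Diff}_\partial(D^n)\to\Omega^n\mathrm O(n)\to\Omega^n\mathrm{PL}(n).$$
Hence $\pi_qB\mathrm{Diff}_\partial(D^n)\cong\pi_{q+n}(\mathrm{PL}(n)/\mathrm O(n))$. The connecting map of the fibration
$$B\mathrm{Diff}_\partial(D^{n+1})\to BC(D^n)\to B\mathrm{Diff}_\partial(D^n)$$
corresponds, up to sign, to stabilisation $\mathrm{PL}(n)/\mathrm O(n)\to\mathrm{PL}(n+1)/\mathrm O(n+1)$.

Since $\pi_i^{\mathbb Q}\mathrm O(d)=0$ for $i>2d-5$, we identify
$$\pi_q^{\mathbb Q}B\mathrm{Diff}_\partial(D^d)=\pi^{\mathbb Q}_{q+d}\mathrm{PL}(d)\qquad(q\ge2d-6).\tag{2}$$

**(T2) Embedding calculus** ([BdBW], [KK2]; see also [KK1, §8]). Let $T_r$, for $r\ge2$, be the $r$-th stage of the embedding calculus tower for self-embeddings of $D^d$ relative to the boundary. There is a fibre sequence
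$$T_r\to\Omega^d\mathrm O(d)\to\Omega^d\mathrm{Aut}(E_{d,\le r}).$$
The sequence in (T1) maps to it, by the canonical map on the left and by (1) on the right. This comparison uses the Alexander trick for homeomorphisms and its operadic version. It does not use topological smoothing theory, and it holds for $d=4$.

**(T3) Rationalisation** ([FTW, §10], [KK1, §7]). For finite $r$ and $i\ge2$, the map $\pi_i^{\mathbb Q}\mathrm{Aut}(E_{d,\le r})\to\pi_i\mathrm{Aut}(E^{\mathbb Q}_{d,\le r})$ is an isomorphism.

**(T4) Trivalent classes** ([Wa1, Wa2]; [BW1, Theorems 1.1 and 1.3]). If $k\ge2$ and $\mathcal A_k\ne0$, then some element of $R_{k(d-3)}(D^d)$ has a nonzero trivalent Kontsevich number. These numbers are recalled in §3.

### Graphs

Let $\mathfrak g$ be Kontsevich's dg Lie algebra $\mathsf{GC}^2_d$. It is spanned by connected graphs whose vertices have valence at least $2$, with self-loops allowed. The edges are ordered, and reordering acts by the sign of the permutation. In particular, a graph vanishes if one of its automorphisms permutes the edges oddly.

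A graph with first Betti number $g$ and $e$ edges has *bidegree* $(g,e)$ and homological degree $dg-e$. The differential $\delta$ splits vertices and has bidegree $(0,1)$. The bracket is the graded commutator of insertion into vertices, and it adds bidegrees. Write $H^{g,e}$ for the homology in bidegree $(g,e)$.

**(G1)** [Wi, Proposition 3.4]. For $g=1$, the homology has a basis consisting of the polygons with $e\equiv1\pmod4$ edges. Let $t$ be the polygon with one edge. For $g\ge2$, the homology is computed by the subalgebra $\mathfrak g'$ of graphs with no self-loops and all valences at least $3$. So for $g\ge2$ it vanishes when $e>3g-3$, and $H^{k+1,3k}=\mathcal A_k$.

**(G2)** (Willwacher [Wi], Brown [Br]). For $g\ge2$ and $e<2g$, we have $H^{g,e}=0$. The Lie algebra $\bigoplus_wH^{w,2w}$ is the graded Grothendieck–Teichmüller Lie algebra $\mathfrak{grt}_1$. It contains a free Lie algebra on classes $\sigma_w\in H^{w,2w}$, for $w=3,5,7,\dots$

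**(G3)** (Computer calculations; see the tables in [KWZ, BrW].) For $2\le g\le7$, the group $H^{g,e}$ is one-dimensional when
$$(g,e)=(3,6),\ (5,10),\ (6,15),\ (7,14),$$
and is zero otherwise.

**(G4)** (Fresse–Willwacher [FW, Theorem 1]). There is an equivalence of simplicial monoids $\mathrm{Aut}(E_d^{\mathbb Q})\simeq\mathbb Q^\times\ltimes Z_\bullet(\mathfrak g)$. Here $Z_\bullet(\mathfrak g)$ is the exponential simplicial group of the completion of $\mathfrak g$, and $\mu\in\mathbb Q^\times$ acts in bidegree $(g,e)$ by $\mu^g$. Consequently the positive-degree truncation of $\mathfrak g$ is a Quillen model for the universal cover of $B\mathrm{Aut}(E_d^{\mathbb Q})$; see [Be] for this passage.

By (1) and (G4) we obtain a homomorphism of graded Lie algebras in positive degrees,
$$\varphi:\pi_*^{\mathbb Q}\mathrm{PL}(d)\to H_*(\mathfrak g),$$
where the source carries the Samelson product.

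By (G1), homology with $g=1$ lies in odd degrees at most $d-1$. Homology with $g\ge2$ lies in degrees at least $(d-3)g+3$. In particular, completion does not change $H_*(\mathfrak g)$. Together with (G3), these bounds give
$$H_0(\mathfrak g)=0,\quad H_{d-1}(\mathfrak g)=\mathbb Q\,t,\quad H_{3d-6}(\mathfrak g)=H^{3,6},\quad H_{6d-15}(\mathfrak g)=H^{6,15}.\tag{3}$$

On $H_{\ge d}(\mathfrak g)$, the grading $e-2g$ is additive under brackets, and it is nonnegative by (G2). So the projection $\rho$ onto the part with $e=2g$ is a Lie homomorphism. Put
$$\psi=\rho\varphi:\pi^{\mathbb Q}_{\ge d}\mathrm{PL}(d)\to\mathfrak{grt}_1 .$$
It sends degree $(d-2)w$ to weight $w$ and vanishes in all other degrees. In particular it vanishes in odd degrees.

## 3. The homomorphism φ detects Watanabe's classes

Fix $k\ge2$, and put $r=2k$, $m=3k$ and $q=k(d-3)$.

Let $Y\to S^q$ be a smooth $\mathbb R^d$-bundle with structure group $\mathrm{Diff}_\partial(D^d)$. Give it a vertical framing that is standard near infinity and on the base fibre. Let $Y[r]$ be the fibrewise Fulton–MacPherson compactification of the space of $r$ distinct points, in which points may collide or go to infinity. It is a compact manifold with corners of dimension $q+rd=m(d-1)$.

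The framing defines a map $\partial Y[2]\to S^{d-1}$. On the faces at infinity this is the limit of the Gauss map $(y-x)/|y-x|$. A *propagator* is a closed $(d-1)$-form $\omega$ on $Y[2]$ whose boundary value is the pullback of the unit volume form.

Let $\mathcal G$ be the set of connected simple trivalent graphs on $\{1,\dots,r\}$ with directed edges numbered $1,\dots,m$. For a linear map $\nu:\mathcal A_k\to\mathbb Q$, the *Kontsevich number* is, up to normalisation,
$$Z_\nu(Y)=\sum_{\Gamma\in\mathcal G}\nu(\Gamma)\int_{Y[r]}p_1^*\omega\wedge\dots\wedge p_m^*\omega .$$
Here $p_i:Y[r]\to Y[2]$ records the ends of the $i$-th edge of $\Gamma$.

This number is independent of $\omega$ and is additive on homotopy classes of framed bundles [Ko, Wa2]. The groups $\pi_{q+d-1}\mathrm{SO}(d)$ and $\pi_{q+d}\mathrm{SO}(d)$ are finite. So $Z_\nu$ is independent of the framing and defines a linear map on the group (2).

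**Proposition 4.** *If $\zeta\in\pi^{\mathbb Q}_{q+d}\mathrm{PL}(d)$ and $\varphi(\zeta)=0$, then $Z_\nu(\zeta)=0$ for every $\nu$.*

To prove this, we allow the propagator of an edge to depend on all the vertices.

### 3.1 Gauss data

A *Gauss datum* on $Y$ assigns continuously, to $u\in S^q$ and $\mathbf x\in(Y_u\cup\infty)^r$,

* a linear isomorphism $A(x;\mathbf x):T_xY_u\to\mathbb R^d$ for each $x\in Y_u$, and
* a unit vector $G(c;\mathbf x)\in S^{d-1}$ for each $c\in Y_u[2]$.

We impose three conditions.

1. Both are symmetric in the entries of $\mathbf x$, and $G$ changes sign when the two points of $c$ are exchanged.
2. If $c$ is a collision at $x$ in direction $v$, then $G(c;\mathbf x)$ is the direction of $A(x;\mathbf x)v$.
3. $A$ is the identity for $|x|\ge2$, and $G$ is the standard Gauss map on the faces at infinity.

A Gauss datum, or a homotopy of Gauss data, can be uniformly approximated by a smooth one. First approximate $A$ and symmetrise. Then approximate $G$ as an $\mathbb R^d$-valued function with the resulting boundary values, symmetrise, and normalise. If one end of a homotopy is independent of $\mathbf x$, this property can be kept.

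Put $\Sigma=(S^{d-1})^m$. A Gauss datum and a graph $\Gamma\in\mathcal G$ define a map
$$G_\Gamma:Y[r]\to\Sigma,\qquad c\mapsto\big(G(p_i(c);\mathbf x(c))\big)_{i=1}^m,$$
where $\mathbf x(c)$ is the underlying tuple of points of $c$.

Call a form on $\Sigma$ or $\Sigma\times[0,1]$ *admissible* if it is invariant under the antipodal map of each factor and alternating under permutations of the factors. Since $d$ is even, the product volume form $\mathrm{vol}$ is admissible. For a smooth Gauss datum and an admissible top-degree form $\theta$ on $\Sigma$, put
$$J(G,\theta)=\sum_{\Gamma\in\mathcal G}\nu(\Gamma)\int_{Y[r]}G_\Gamma^*\theta .$$

If the datum is independent of $\mathbf x$, then $A$ is a framing and $G$ pulls back the volume form of $S^{d-1}$ to a propagator. In that case $J(G,\mathrm{vol})$ is the Kontsevich number for the framing $A$.

**Lemma 5.** *$J(G,\theta)$ depends only on $\int_\Sigma\theta$ and the smooth homotopy class of the datum.*

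*Proof.* Two admissible top-degree forms with equal integrals differ by the differential of an admissible form, by averaging. So they are the ends of a closed admissible form $\Theta$ on $\Sigma\times[0,1]$.

A homotopy of data gives maps $Y[r]\times[0,1]\to\Sigma\times[0,1]$. By Stokes's theorem, it suffices to show that the weighted integrals of $\Theta$ over the sets $F\times[0,1]$ sum to zero, where $F$ runs over the open codimension-one faces of $Y[r]$. Each such set has dimension $m(d-1)$. Its contribution is therefore zero if the map has smaller rank everywhere on it.

*Faces at infinity.* Suppose a nonempty set $S$ of vertices goes to infinity. Then $h\ge3|S|/2$ edges meet $S$. By condition 3, their coordinates depend only on the configuration of $S$ at infinity, which has $d|S|-1$ parameters. The rank is at most
$$(d|S|-1)+(m-h)(d-1)+1.$$
This is less than $m(d-1)$, because $3(d-1)/2>d$.

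*Collision faces.* Suppose a set $S$ with $|S|\ge2$ collides at a finite point $x$. The tuple $\mathbf x$ depends only on the configuration in which $S$ is collapsed to $x$. Using $A(x;\mathbf x)$, identify $F\times[0,1]$ with
$$\mathrm{Conf}_{r-|S|+1}(Y)\times[0,1]\times\big(\mathrm{Conf}_S(\mathbb R^d)/\text{translations and dilations}\big).$$
Let $\Gamma_S$ be the subgraph induced on $S$. The coordinates of its edges are the usual directions in the last factor. All other coordinates are independent of the last factor. There are four cases.

(i) *$S$ contains all vertices.* The map is independent of the first factor, so the integral is zero.

(ii) *$\Gamma_S$ is disconnected, or $|S|\ge3$ and $\Gamma_S$ has a univalent vertex.* Translate a component, or slide the univalent vertex along its edge. This is a nontrivial motion in the last factor that leaves the map unchanged. The integral is zero.

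(iii) *$|S|\ge3$ and neither (i) nor (ii) applies.* Since $\Gamma$ is connected, some vertex $i$ is bivalent in $\Gamma_S$. Let $j$ and $l$ be its neighbours. Kontsevich's involution $y_i\mapsto y_j+y_l-y_i$ of the last factor is defined off a null set. It preserves orientation because $d$ is even. It exchanges two coordinates of $\Sigma$, up to antipodal maps, and so changes the sign of $\Theta$. The integral is zero.

(iv) *$\Gamma_S$ is a single edge.* Renumber so that this edge is first. The map is then determined by the contracted graph $\Gamma'$. Indeed, up to order, $\mathbf x$ is the tuple of vertices of $\Gamma'$ with its unique four-valent vertex counted twice. By condition 1 and admissibility, the integral is unchanged by renumbering vertices or reversing edges, and it is alternating in the edge numbering.

Collect the terms of type (iv) by the isomorphism class of $\Gamma'$. The coefficient of each integral is a multiple of $\nu(\delta\Gamma')$. This vanishes by the IHX relation. ∎

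### 3.2 Proof of Proposition 4

By (T3), a positive multiple of $\zeta$ is represented by a class that vanishes in $\pi_{q+d}\mathrm{Aut}(E_{d,\le r})$. Replace $\zeta$ by this multiple. By (T2), the corresponding smooth family $f:S^{q-1}\to\mathrm{Diff}_\partial(D^d)$ becomes null-homotopic in $T_r$. Choose an extension $\Phi:D^q\to T_r$.

**The model for $T_r$.** We use Weiss's model [We1]. Let $\mathcal O$ be the poset of open subsets of $S^d=\mathbb R^d\cup\infty$ consisting of the exterior of $D^d$, an open collar of $\partial D^d$ in $D^d$, and at most $r$ further disjoint open balls. Then
$$T_r=\operatorname{holim}_{U\in\mathcal O}\mathrm{Emb}(U,S^d),$$
where embeddings are the identity near $S^d\setminus\operatorname{int}D^d$.

Thus, for each chain $U_0\subset\dots\subset U_p$, the map $\Phi$ gives a continuous family of embeddings
$$\Phi_{u,\kappa}:U_0\to S^d,\qquad u\in D^q,\ \kappa\in\Delta^p.$$
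These families are compatible with faces. For $u\in S^{q-1}$ they are restrictions of $f_u$.

**Choosing embeddings near finite sets.** Let $K$ be a compact polyhedron. Let $z\mapsto S(z)$ be a continuous family, indexed by $K$, of subsets of $S^d$ with at most $r$ points. Let $\widetilde K\to K$ be the realisation of the semi-simplicial space of tuples
$$(z,\ U_0\subsetneq\dots\subsetneq U_p)\quad\text{with}\quad S(z)\subset U_0 .$$
The last condition is open, so $\widetilde K\to K$ is a Serre microfibration [GRW, Proposition 2.8].

Its fibre over $z$ is the realisation of the poset of all $U\in\mathcal O$ containing $S(z)$. This poset is nonempty and downward directed: use a thin collar and small balls. So the fibres are contractible. By [We2, Lemma 2.2], the map is an acyclic Serre fibration. Hence any section over a subpolyhedron extends over $K$.

Apply this to the symmetric products $\mathrm{Sym}^rS^d$ and $\mathrm{Sym}^2S^d$. We obtain sections $\kappa_0(\mathbf x)$ and $\kappa_1(x,y)$. Then apply it to
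$$K=\mathrm{Sym}^2S^d\times\mathrm{Sym}^rS^d\times[0,1],\qquad S(x,y;\mathbf x;s)=\{x,y\}.$$
We obtain a section $\kappa(x,y;\mathbf x;s)$ such that

* $\kappa(x,y;\mathbf x;0)=\kappa_0(\mathbf x)$ whenever $x$ and $y$ occur in $\mathbf x$;
* $\kappa(x,y;\mathbf x;1)=\kappa_1(x,y)$.

The set on which these values are prescribed is closed and semialgebraic, so it is a subpolyhedron.

**A homotopy of Gauss data.** Form $Y$ by gluing $D^q_-\times\mathbb R^d$ to $D^q_+\times\mathbb R^d$ along $(u,x)\mapsto(u,f_u(x))$. Over $D^q_+$, use the standard Gauss map and framing. Over $D^q_-$, put
$$G_s(x,y;\mathbf x)=\frac{\Phi_{u,\kappa}(y)-\Phi_{u,\kappa}(x)}{|\Phi_{u,\kappa}(y)-\Phi_{u,\kappa}(x)|},\qquad\kappa=\kappa(x,y;\mathbf x;s).$$
Let $A_s(x;\mathbf x)$ be the derivative at $x$ of the embedding $\Phi_{u,\kappa}$ with $\kappa=\kappa(x,x;\mathbf x;s)$.

The embeddings vary continuously in the $C^1$ topology and are the identity near infinity. So $G_s$ extends continuously to the compactification and satisfies conditions 1–3. The two definitions agree over the equator. We have constructed a homotopy of Gauss data, and at $s=1$ it is independent of $\mathbf x$.

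**Vanishing at $s=0$.** Let $N\subset\Sigma$ be the closure of the union, over $\Gamma\in\mathcal G$, of the images of the standard direction maps $\mathrm{Conf}_r(\mathbb R^d)\to\Sigma$. It is semialgebraic of dimension at most $rd<\dim\Sigma$. It is invariant under permutations and antipodal maps of the factors. So there is an admissible form $\theta$ of integral $1$ whose support is disjoint from $N$.

At $s=0$, all the edge directions of a configuration $\mathbf x$ over $D^q_-$ are computed with the same embedding $\Phi_{u,\kappa_0(\mathbf x)}$. Over $D^q_+$ they are standard. Thus every map $(G_0)_\Gamma$ takes values in $N$.

Approximate the homotopy by a smooth one, keeping it standard over the centre of $D^q_+$. If the approximation is close enough, the maps $(G_0)_\Gamma$ still miss the support of $\theta$. Lemma 5 gives
$$Z_\nu(Y)=J(G_1,\mathrm{vol})=J(G_0,\theta)=0.\qquad∎$$

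## 4. A derivation on the rational homotopy of PL(d)

Let $\tau\in\pi^{\mathbb Q}_{d-1}\mathrm{PL}(d)$ be the clutching class of the tangent bundle of $S^d$.

**Lemma 6.**

(a) *$[\tau,\tau]=0$, and $\tau$ maps to zero in $\pi_*^{\mathbb Q}\mathrm{PL}(d+1)$.*

(b) *$[\tau,\zeta]=0$ for every $\zeta\in\pi_n^{\mathbb Q}\mathrm{PL}(d)$ with $n\ge d$.*

(c) *$\varphi(\tau)$ is a nonzero multiple of $t$.*

*Proof.* (a) The class $\tau$ comes from $\mathrm{SO}(d)$, whose rational Samelson products vanish. Also $TS^d\oplus\mathbb R$ is trivial.

(b) Taking germs identifies the group of PL homeomorphisms of $S^d$ fixing a point with $\mathrm{PL}(d)$, up to homotopy. This follows from isotopy extension and the Alexander trick [KL]. The universal PL sphere bundle is therefore a fibration
$$S^d\to B\mathrm{PL}(d)\to B\mathrm{PL}(S^d),$$
whose first map classifies the tangent bundle.

So $\tau$ dies in the base, and hence so does the Whitehead product corresponding to $[\tau,\zeta]$. That product therefore comes from $\pi^{\mathbb Q}_{n+d}S^d$. This group is zero because $n+d>2d-1$.

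(c) The group $\mathrm{Aut}(E_d^{\mathbb Q})$ acts on $E_d^{\mathbb Q}(2)\simeq S^{d-1}_{\mathbb Q}$. Under this action, $\varphi(\tau)$ gives the rationalised unit tangent bundle of $S^d$, which has Euler number $2$. So $\varphi(\tau)\ne0$. Now use (3). ∎

We rescale $\tau$ so that $\varphi(\tau)=t$.

We next recall a Lie–Massey product. Let $(\mathfrak p,\partial)$ be a dg Lie algebra over $\mathbb Q$. Suppose $\eta$ is a homology class of odd degree and $\zeta$ is a class with $[\eta,\eta]=[\eta,\zeta]=0$. Choose representing cycles $h$ and $z$, and choose $s$ and $z'$ with
$$\partial s=-\tfrac12[h,h],\qquad\partial z'=-[h,z].$$
By the Jacobi identity, the element
$$[h,z']+[s,z]\tag{4}$$
is a cycle.

**Lemma 7.** *The class of* (4) *is independent of all choices modulo $[\eta,H_*\mathfrak p]+[H_*\mathfrak p,\zeta]$. If $h$ and $s$ are fixed, it is independent of the remaining choices modulo $[\eta,H_*\mathfrak p]$.*

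*Proof.* Changing $z'$ or $s$ by a cycle produces the stated indeterminacies.

If $z$ is replaced by $z+\partial y$, use $z'+[h,y]$. Then (4) changes by $-\partial[s,y]$.

If $h$ is replaced by $h+\partial y$, use $s+[h,y]+\frac12[\partial y,y]$ and $z'-[y,z]$. Then (4) changes by $\partial\big([y,z']-\frac12[y,[y,z]]\big)$. ∎

Denote the resulting coset by $\langle\eta,\eta,\zeta\rangle$. It is natural under dg Lie homomorphisms and invariant under quasi-isomorphisms. Through Quillen's models, it is therefore natural for maps of simply connected spaces.

Put
$$P=\bigoplus_{n\ge d}\pi_n^{\mathbb Q}\mathrm{PL}(d),\qquad \mathcal I=\ker\big(P\to\pi_*^{\mathbb Q}\mathrm{PL}(d+1)\big).$$
Then $\mathcal I$ is a Lie ideal of $P$. By (T1) and (2),
$$\mathcal I_{q+d}\subset R_q(D^d)\qquad(q\ge2d-6),\tag{5}$$
with equality if $\pi^{\mathbb Q}_{q+d}\mathrm O(d+1)=0$. In particular, equality holds if $q+d$ is even or at least $2d$.

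**Proposition 8.** *There is a derivation $D:P\to P$ of degree $2d-1$ such that $D\zeta\in\langle\tau,\tau,\zeta\rangle$ for all homogeneous $\zeta$. It satisfies $D(\mathcal I)\subset\mathcal I$.*

*Proof.* Let $\mathfrak p$ be a Quillen model of the universal cover of $B\mathrm{PL}(d)$. By Lemma 6(a), we can fix $h$ and $s$ as above for $\eta=\tau$. Define $D\zeta$ to be the class of (4). By Lemma 6(b), the element $z'$ exists, and the remaining indeterminacy in Lemma 7 is zero. So $D$ is well defined and linear.

Given cycles $z_1$ and $z_2$, we may take $[z_1,z_2]'=[z_1',z_2]+[z_1,z_2']$. Write $\tilde Dz$ for the cycle (4). The Jacobi identity gives
$$\tilde D[z_1,z_2]=[\tilde Dz_1,z_2]+(-1)^{|z_1|}[z_1,\tilde Dz_2]-\partial[z_1',z_2'].$$
So $D$ is a derivation.

If $\zeta\in\mathcal I$, then both $\tau$ and $\zeta$ vanish in $\pi_*^{\mathbb Q}\mathrm{PL}(d+1)$. By naturality, the image of $D\zeta$ lies in $\langle0,0,0\rangle$. This coset is $\{0\}$ by Lemma 7. ∎

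## 5. A computation with graphs

Put $\nabla=[t,-]$ on $\mathfrak g$. Inserting $\Gamma$ into $t$ adds an edge between every ordered pair of vertices of $\Gamma$. Inserting $t$ into $\Gamma$ adds a self-loop at each vertex. The self-loops cancel in the commutator. So $\nabla\Gamma$ is twice the sum of all ways of adding an edge between two distinct vertices.

The operator $\nabla$ is a derivation of bidegree $(1,1)$. It anticommutes with $\delta$ and preserves $\mathfrak g'$.

**Lemma 9.** *There is a class $x\in H^{6,15}$ such that $\langle t,t,x\rangle$ is defined and $\rho$ sends each of its elements to $[\sigma_3,\sigma_5]$.*

*Proof.* **Step 1: the pentagon.** Let $L$ be the pentagon, $M$ the complete graph $K_4$ minus an edge, and $Q$ the pentagon with one chord. The only nontrivial automorphism of $Q$ acts on its edges as two transpositions, so $Q\ne0$. We claim that
$$\delta L=0,\qquad\nabla L\in\mathbb Q^\times Q,\qquad\delta M\in\mathbb Q^\times Q,\qquad\nabla M\in\mathbb Q^\times K_4 .$$

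The first statement holds because the hexagon has an odd automorphism.

For the second, graphs with double edges vanish. The five chords of $L$ are permuted transitively by rotations, which are even on edges. So their contributions add.

For the third, $M$ consists of paths of lengths $1,2,2$ between its two trivalent vertices. Every splitting inserts a new edge into one of these paths, and consecutive positions of the new edge give opposite signs. The two terms for the path of length $1$ cancel. The three terms for each path of length $2$ leave one copy of $\pm Q$. An even automorphism exchanges these two paths, so the two copies add.

The fourth holds because only one edge can be added to $M$ without creating a double edge.

Consequently, there is a nonzero multiple $L'$ of $M$ with $\delta L'=-\nabla L$. The graph $K_4$ spans $H^{3,6}$. After rescaling $L$ and $L'$ together, we may assume that $\nabla L'$ represents $\sigma_3$.

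**Step 2: a representative of $\sigma_5$.** Represent $\sigma_5$ by a cycle $y\in\mathfrak g'$ of bidegree $(5,10)$. Then $\nabla y$ is a cycle of bidegree $(6,11)$. By (G2), it is the boundary of an element of $\mathfrak g'$ of bidegree $(6,10)$.

The only simple graph of that bidegree is $K_5$. It vanishes, because a transposition of vertices induces three transpositions of edges. Hence $\nabla y=0$.

**Step 3: the triple product.** Put $z=[L,y]$ and $z'=[L',y]$, of bidegrees $(6,15)$ and $(7,15)$. Steps 1 and 2 give
$$\delta z=0,\qquad\delta z'=-[t,z],\qquad[t,z']=[\nabla L',y].$$
The elements $t$, $z$ and $z'$ have degree at least $3$, so they lie in the truncation in (G4). Also $[t,t]=0$, so we may take $s=0$ in (4). If $x$ is the class of $z$, we obtain
$$[\sigma_3,\sigma_5]\in\langle t,t,x\rangle .$$

In this degree, $\rho$ extracts the component of bidegree $(8,16)$. The corresponding component of the indeterminacy is
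$$[t,H^{7,15}]+[H^{2,1},x],$$
which vanishes by (G3). ∎

## 6. Proofs of the main results

### Proof of Theorem 1

By (G3), the spaces $\mathcal A_2=H^{3,6}$ and $\mathcal A_5=H^{6,15}$ are one-dimensional. By (T4) and the equality case of (5), both $\mathcal I_{3d-6}$ and $\mathcal I_{6d-15}$ contain classes with nonzero Kontsevich number. By Proposition 4, $\varphi$ is nonzero on these classes.

The target groups are one-dimensional by (3). After rescaling, we obtain
$$\alpha\in\mathcal I_{3d-6},\quad\varphi(\alpha)=\sigma_3,\qquad\qquad\xi\in\mathcal I_{6d-15},\quad\varphi(\xi)=x .$$

Put $\beta=D\xi$. By Proposition 8, it lies in $\mathcal I_{8d-16}$. By naturality, $\varphi(\beta)\in\langle t,t,x\rangle$. Lemma 9 therefore gives
$$\psi(\alpha)=\sigma_3,\qquad\psi(\beta)=[\sigma_3,\sigma_5].$$

**(a)** The classes $\alpha$ and $\beta$ have the even degrees $3(d-2)$ and $8(d-2)$. So $a\mapsto\alpha$, $b\mapsto\beta$ defines a Lie homomorphism $j:\mathfrak f\to\mathcal I$ that sends weight $w$ to degree $(d-2)w$.

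By (G2), $\sigma_3$ and $\sigma_5$ generate a free Lie algebra. By the Shirshov–Witt theorem, its subalgebra generated by $\sigma_3$ and $[\sigma_3,\sigma_5]$ is free. These two elements do not commute, so they generate it freely.

Hence $\psi j$ is injective, and so is $j$. Together with (5), this proves (a). A graph of bidegree $(w,2w)$ has $w+1$ vertices and therefore excess $w-3$. This proves the final assertions of the theorem.

**(b)** Consider the graded subspace
$$\mathfrak n=\{y\in\mathfrak f:\ \psi j(y)\in\psi D(\mathcal I_{\mathrm{odd}})\}.$$
It contains $b$, because $\beta=D\xi$ and $\xi$ has odd degree.

We claim that $\mathfrak n$ is an ideal. Suppose $\psi j(y)=\psi D\zeta$ with $\zeta\in\mathcal I_{\mathrm{odd}}$, and let $u\in\mathfrak f$. Then $[ju,\zeta]\in\mathcal I_{\mathrm{odd}}$. Since $D$ is a derivation and $\psi\zeta=0$,
$$\psi D[ju,\zeta]=[\psi Dju,\psi\zeta]+[\psi ju,\psi D\zeta]=\psi j[u,y].$$
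This proves the claim.

The ideal generated by $b$ contains $\mathfrak f_w$ for every $w\ne3$. So for $w\ge8$, the image of
$$\psi D:\mathcal I_{(d-2)w-2d+1}\to H^{w,2w}$$
contains the $\ell_w$-dimensional space $\psi j(\mathfrak f_w)$. Now apply (5). ∎

### Proof of Corollary 2

For $i,l\ge1$, the word $a^ib^l$ is a Lyndon word, so $\ell_{3i+8l}>0$. Hence $\ell_w>0$ for
$$w=3,\,8,\,11,\,14,\,17,\,19,\,20,\,22,\,23$$
and for all $w\ge25$.

For $d=4$, the degrees in Theorem 1 are $q=2w-4$ and $q=2w-11$. This gives the stated list. The growth estimate follows from $\sqrt\lambda>1.07$.

Finally, $\pi^{\mathbb Q}_{q-1}C(D^4)$ surjects onto $R_q(D^4)$, and $\mathrm{Diff}(S^4)\simeq\mathrm O(5)\times\mathrm{Diff}_\partial(D^4)$. ∎

### Proof of Corollary 3

(a) Choose round discs $D_0\subset X\subset D_1$. Extension by the identity sends $R_q(D_0)$ into $R_q(X)$. It is injective, because the composite $\mathrm{Diff}_\partial(D_0)\to\mathrm{Diff}_\partial(X)\to\mathrm{Diff}_\partial(D_1)$ is an equivalence.

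(b) By (1), $\varphi$ factors through $\pi_*^{\mathbb Q}\mathrm{Top}(d)$. Lemma 6 holds for $\mathrm{Top}(d)$ with the same proof, since $\mathrm{Top}(d)$ is the stabiliser of a point in $\mathrm{Homeo}(S^d)$. So the derivation $D$ can also be constructed on $\pi^{\mathbb Q}_{\ge d}\mathrm{Top}(d)$. Repeat the proof of Theorem 1 with this Lie algebra in place of $\mathcal I$, starting from the images of $\alpha$ and $\xi$.

(c) Put $n=q+d=(d-2)w$. We have $\pi^{\mathbb Q}_{n-1}\mathrm O(d-1)=0$. So by (T1), the kernel of
$$\pi_q^{\mathbb Q}B\mathrm{Diff}_\partial(D^d)\to\pi_q^{\mathbb Q}BC(D^{d-1})$$
is the image of $\pi_n^{\mathbb Q}\mathrm{PL}(d-1)$ in $\pi_n^{\mathbb Q}\mathrm{PL}(d)$. This image is fixed by conjugation with the reflection in the last coordinate.

By (G4) and $H_0(\mathfrak g)=0$, the reflection acts on $H^{g,e}$ by $\mu^g$ for some $\mu\in\mathbb Q^\times$. It negates the Euler number, so it sends $t$ to $-t$. Thus $\mu=-1$.

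For odd $w$, it follows that $\psi$ vanishes on the kernel. Since $\psi j$ is injective, $j(\mathfrak f_w)$ injects into $\pi_q^{\mathbb Q}BC(D^{d-1})$. ∎
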